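\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Db}{D^{b}_{\mathrm{Coh}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\coker}{coker}

\title{Phantoms on Rational Surfaces and Plane Cubics}
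\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which unnodal complex rational surfaces admit a phantom subcategory: they are exactly those with no anticanonical divisor. More generally, for points of $\PP^{2}$ subject to five explicit conditions extending those that define del Pezzo surfaces, the blowup admits a phantom if and only if the points lie on no cubic. The phantoms come from a new construction with ten line bundles and three bundles of rank two. It needs no interpolation theorems, works in every characteristic, and produces phantoms on Coble surfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety. An admissible subcategory $\cA\subset\Db(X)$ is called a \emph{phantom} if $\cA\neq0$ and $K_{0}(\cA)=0$.

The earliest phantoms came from surfaces of general type \cite{GO,BGKS}. Krah \cite{Krah} then found one on the blowup of $\PP^{2}$ in ten general points. Mattoo \cite{Mattoo} constructed objects in it and showed that, together with its embedding, it remembers the cubics through nine of the ten points. Further examples live on the blowup in eleven general points \cite{Looming,MXY1} and on general blowups of Hirzebruch surfaces \cite{Looming,HLSZ}, and Krah's surface carries infinitely many \cite{MXY2}. In the other direction, there are no phantoms on del Pezzo surfaces \cite{Pirozhkov}, on blowups in very general points of a smooth cubic \cite{BoK}, or on any surface with a smooth anticanonical curve \cite[Appendix B]{MXY1}.

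This leaves the basic question of which rational surfaces have a phantom. The examples above are all obtained by applying an isometry of $\Pic(X)$ to a collection of line bundles. One must then prove that certain linear systems of high degree are empty (up to degree $38$ in \cite{Krah}), using cases of the SHGH conjecture, degenerations, or a computer. The method therefore treats general members of a few families, and it does not identify the property of the surface that is responsible for the phantom.

In this paper we answer the question for all \emph{unnodal} rational surfaces, meaning those with no smooth rational curve of self-intersection at most $-2$.

\begin{theorem}[Theorem \ref{unnodal}]\label{intro-unnodal}
An unnodal complex rational surface $X$ admits a phantom if and only if $H^{0}(X,\OO_{X}(-K_{X}))=0$.
\end{theorem}

Being unnodal imposes infinitely many conditions on the points blown up, but we need only finitely many of them.

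\begin{definition}\label{gp}
A finite set $Z\subset\PP^{2}$ is in \emph{general position} if it contains
\begin{enumerate}
\item no three points on a line,
\item no six points on a conic,
\item no eight points on a cubic that is double at one of them,
\item no ten points on a quartic that is triple at one of them,
\item no ten points on a quintic that is triple at one of them and double at three others.
\end{enumerate}
Curves may be reducible or non-reduced, and multiplicities are lower bounds.
\end{definition}

For at most eight points, this is the classical condition for the blowup to be del Pezzo.

\begin{theorem}[Theorem \ref{criterion}]\label{intro-criterion}
Let $Z\subset\PP^{2}_{\CC}$ be in general position. The blowup of $\PP^{2}$ in $Z$ admits a phantom if and only if $Z$ lies on no cubic.
\end{theorem}

The main new point is existence, which we prove in Section \ref{section-construction} over any algebraically closed field. On the blowup in ten points, we start from an exceptional collection made of ten mutually orthogonal line bundles and three mutually orthogonal bundles of rank two. We \emph{reverse its order} and twist the line bundles by $\omega_{X}$. Some of the vanishings needed for the result to be exceptional hold by Serre duality. Each of the others concerns an extension of two line bundles, one of which is $\omega_{X}^{-1}$. This is how the cubic enters. That the new collection is not full follows from a degree count in the spirit of Kuznetsov's pseudoheight \cite{Kuznetsov}, applied to projected skyscraper sheaves as in \cite{Mattoo}.

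In Section \ref{section-cubic} we treat points on a cubic. For smooth cubics the statement is known, as recalled above. We follow the strategy of Borisov and Kemboi \cite{BoK}, in a form that also covers nodal and cuspidal cubics.

In Section \ref{section-criterion} we deduce the two theorems and apply the construction to special surfaces. The collections of \cite{Krah,MXY2} are never exceptional on a Coble surface, whichever blowdown is used. Nevertheless:

\begin{theorem}[Theorem \ref{coble}]
The blowup of the ten nodes of a rational plane sextic admits a phantom, provided it contains no $(-2)$-curve.
\end{theorem}

The same construction covers, by hand and in every characteristic, the surfaces treated by computer in \cite{HLSZ}. We do not know whether Theorem \ref{intro-unnodal} holds for all rational surfaces (Question \ref{question}).

\section{Preliminaries}

Except where we specify $\CC$, we work over an algebraically closed field $k$ of any characteristic. Surfaces are smooth and projective, and functors between derived categories are derived. We write $\Hom^{*}(M,N)$ for the graded vector space with terms $\Hom^{n}(M,N)=\Hom(M,N[n])$, and $\kappa(x)$ for the skyscraper sheaf at $x$.

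\subsection{Blowups of the plane}

Let $\pi\colon X\to\PP^{2}$ be the blowup in distinct points $p_{1},\dots,p_{n}$, with line class $H$ and exceptional curves $E_{i}$. For a set $S$ of indices put $E_{S}=\sum_{i\in S}E_{i}$. We will use
\[
R\pi_{*}\OO_{X}(E_{S})=\OO_{\PP^{2}},\qquad R\pi_{*}\OO_{X}(-E_{i})=\mathcal{I}_{p_{i}},
\]
and the fact that $\OO_{X}(-E_{i})$ and $\OO_{X}(E_{j}-E_{i})$ are acyclic for $i\neq j$. Pullback along the blowup of a point embeds the derived category as an admissible subcategory \cite{Orlov}. Hence a blowup of a surface with a phantom again has a phantom.

\begin{lemma}\label{acyclic}
Let $D=dH-\sum m_{i}E_{i}$ with $d,m_{i}\geq0$ and $\binom{d+2}{2}=\sum\binom{m_{i}+1}{2}$. If $|D|$ is empty, then $H^{*}(X,\OO_{X}(D))=0$.
\end{lemma}
\begin{proof}
Riemann--Roch gives $\chi(\OO_{X}(D))=0$, and $H^{2}$ vanishes because $(K_{X}-D).H<0$.
\end{proof}

\begin{lemma}\label{tangent}
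Let $\PP^{2}$ be the space of lines in the vector space $W$, and let $\cV=\pi^{*}(T_{\PP^{2}}(-1))$.
\begin{enumerate}
\item $\cV$ is exceptional, and $H^{*}(X,\cV)=W$ is concentrated in degree $0$.
\item $\Hom^{*}(\OO_{X}(E_{i}),\cV)=k$, and its image in $H^{0}(X,\cV)=W$ is the line $p_{i}$. There is an exact sequence
\[
0\to\OO_{X}(E_{i})\to\cV\to\OO_{X}(H-E_{i})\to0.
\]
\item For every $S$, we have $\Hom^{*}(\OO_{X}(H-E_{S}),\cV)=0$ and $\Hom^{*}(\cV,\OO_{X}(E_{S}))=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds on $\PP^{2}$, and $\pi^{*}$ is fully faithful. The evaluation map from $W$ to the fibre of $T_{\PP^{2}}(-1)$ at $p_{i}$ is surjective, with kernel the line $p_{i}$. A generator of this line is a section whose zero scheme is the reduced point $p_{i}$. Its pullback is thus a nowhere vanishing map $\OO_{X}(E_{i})\to\cV$, and the quotient is determined by $c_{1}(\cV)=H$. This proves (2). By the projection formula, both spaces in (3) are the cohomology of $T_{\PP^{2}}(-2)\cong\Omega_{\PP^{2}}(1)$, which is zero.
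\end{proof}

\subsection{Quadratic transformations and general position}\label{quadratic}

Let $I$ be a set of three indices, and suppose that no line through two of the points indexed by $I$ contains a third of the points $p_{1},\dots,p_{n}$. The \emph{quadratic transformation centered at $I$} is a second morphism $\pi'\colon X\to\PP^{2}$, again a blowup in $n$ distinct points. Its line class and exceptional curves are
\[
H'=2H-E_{I},\qquad E_{i}'=H-E_{I\setminus\{i\}}\ \ (i\in I),\qquad E_{i}'=E_{i}\ \ (i\notin I).
\]
These formulas are symmetric in $\pi$ and $\pi'$. For $i\in I$ we have $H'-E_{i}'=H-E_{i}$.

The next lemma shows that both alternatives in Theorem \ref{intro-criterion} occur for every $n\geq10$.

\begin{lemma}\label{nonempty}
General position is a Zariski open condition on $n$ distinct points. It holds for a dense open set of $n$-tuples on any smooth cubic $C$.
\end{lemma}
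\begin{proof}
Openness follows from semicontinuity. Each curve in Definition \ref{gp} has degree $d$ and multiplicities $m_{i}$ with $\sum m_{i}=3d$ and some $m_{i}=1$. Suppose the points lie on $C$. If such a curve does not contain $C$, then $\OO_{C}(\sum m_{i}p_{i})\cong\OO_{C}(d)$, which is a proper closed condition. If it contains $C$, the residual curve has degree $d-3$ and multiplicities $m_{i}-1$. This is impossible for $d\leq4$. For $d=5$ the residual is a conic that is singular at one point and passes through three others, so three of the points are collinear.
\end{proof}

\section{A Phantom from Three Bundles of Rank Two}\label{section-construction}

In this section $X$ is the blowup of $\PP^{2}$ in ten distinct points $Z=\{p_{1},\dots,p_{10}\}$. We split the indices into
\[
I_{1}=\{1,2,3\},\qquad I_{2}=\{4,5,6,7\},\qquad I_{3}=\{8,9,10\},
\]
and put $J_{a}=I_{a}\cup\dots\cup I_{3}$. Thus $J_{1}\supset J_{2}\supset J_{3}$ have $10$, $7$ and $3$ elements. Let
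\[
c_{1}=H,\qquad c_{2}=2H-E_{I_{1}},\qquad c_{3}=E_{I_{3}},
\]
and for $i\in J_{a}$ let $R_{a,i}=c_{a}-2E_{i}-K_{X}$. Explicitly,
\[
R_{1,i}=4H-E_{J_{1}}-2E_{i},\quad
R_{2,i}=5H-2E_{I_{1}}-E_{J_{2}}-2E_{i},\quad
R_{3,i}=3H-E_{I_{1}\cup I_{2}}-2E_{i}.
\]
We assume the following throughout the section.

\begin{condition}\label{cond}\leavevmode
\begin{enumerate}
\item $Z$ lies on no cubic.
\item No line through two of $p_{1},p_{2},p_{3}$ contains a third point of $Z$.
\item The linear systems $|H-E_{I_{3}}|$ and $|2H-E_{I_{1}}-E_{I_{3}}|$ are empty.
\item The twenty linear systems $|R_{a,i}|$ with $i\in J_{a}$ are empty.
\end{enumerate}
\end{condition}

\begin{remark}\label{gp-implies}
The classes $R_{1,i}$, $R_{2,i}$ and $R_{3,i}$ are of the types (4), (5) and (3) in Definition \ref{gp}. So ten points in general position that lie on no cubic satisfy Condition \ref{cond}, in any order.
\end{remark}

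\subsection{The bundles}

Let $\pi'\colon X\to\PP^{2}$ be the quadratic transformation centered at $I_{1}$, which exists by Condition \ref{cond}(2). Define
\[
\cV_{1}=\pi^{*}(T_{\PP^{2}}(-1)),\qquad \cV_{2}=\pi'^{*}(T_{\PP^{2}}(-1)),
\]
and define $\cV_{3}$ by the exact sequence
\begin{equation}\label{V3}
0\to\OO_{X}\to\bigoplus_{i\in I_{3}}\OO_{X}(E_{i})\to\cV_{3}\to0,
\end{equation}
whose first map is given by the canonical sections. The curves $E_{i}$ are disjoint, so $\cV_{3}$ is locally free. Each $\cV_{a}$ has rank two and determinant $\OO_{X}(c_{a})$.

\begin{lemma}\label{sections}
If $i\notin J_{a}$, then $\Hom^{*}(\OO_{X}(E_{i}),\cV_{a})=0$. If $i\in J_{a}$, then $\Hom^{*}(\OO_{X}(E_{i}),\cV_{a})=k$ and there is an exact sequence
\begin{equation}\label{extension}
0\to\OO_{X}(E_{i})\to\cV_{a}\to\OO_{X}(c_{a}-E_{i})\to0.
\end{equation}
\end{lemma}
\begin{proof}
For $a=1,2$ and $i\in J_{a}$, this is Lemma \ref{tangent}(2) for $\pi$ and $\pi'$. For $a=2$ and $i\in I_{1}$, we have $E_{i}=H'-E'_{I_{1}\setminus\{i\}}$, so Lemma \ref{tangent}(3) for $\pi'$ applies.

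For $a=3$, apply $\Hom^{*}(\OO_{X}(E_{i}),-)$ to \eqref{V3}. The only term that contributes is the summand $\OO_{X}(E_{i})$, which is present exactly when $i\in I_{3}$. If $I_{3}=\{i,j,l\}$, this summand injects into $\cV_{3}$ with quotient
\[
\coker\bigl(\OO_{X}\to\OO_{X}(E_{j})\oplus\OO_{X}(E_{l})\bigr)\cong\OO_{X}(E_{j}+E_{l}).\qedhere
\]
\end{proof}

\begin{lemma}\label{orthogonal}
The bundles $\cV_{a}$ are exceptional, and $\Hom^{*}(\cV_{a},\cV_{b})=0$ for all $a\neq b$.
\end{lemma}
\begin{proof}
Lemma \ref{tangent}(1) shows that $\cV_{1}$ and $\cV_{2}$ are exceptional. Lemma \ref{tangent}(2) for $\pi'$ gives
\[
0\to\OO_{X}(H-E_{2}-E_{3})\to\cV_{2}\to\OO_{X}(H-E_{1})\to0.
\]
So $\Hom^{*}(\cV_{2},\cV_{1})=0$ by Lemma \ref{tangent}(3) for $\pi$. Exchanging $\pi$ and $\pi'$ gives $\Hom^{*}(\cV_{1},\cV_{2})=0$. Both $\pi$ and $\pi'$ contract the curves $E_{i}$ with $i\in I_{3}$. Hence \eqref{V3} and Lemma \ref{tangent}(3) give $\Hom^{*}(\cV_{a},\cV_{3})=0$ for $a=1,2$.

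It remains to compute $\Hom^{*}(\cV_{3},\cV_{a})$. By \eqref{V3} and Lemma \ref{sections}, it is the cohomology of the two-term complex
\[
k^{3}=\bigoplus_{i\in I_{3}}\Hom(\OO_{X}(E_{i}),\cV_{a})\longrightarrow H^{0}(X,\cV_{a}).
\]
For $a=3$ this is the quotient map $k^{3}\to k^{3}/k$, so $\cV_{3}$ is exceptional. For $a=1,2$, Lemma \ref{tangent}(2) shows that it is an isomorphism unless the images of $E_{8},E_{9},E_{10}$ under $\pi$, respectively $\pi'$, are collinear. That would make $H-E_{I_{3}}$ or $H'-E_{I_{3}}$ effective, contrary to Condition \ref{cond}(3).
\end{proof}

\subsection{Reversing the order}

The natural way to order these bundles is
\[
\{\OO_{X}(E_{i})\}_{i\in I_{3}},\ \cV_{3},\ \{\OO_{X}(E_{i})\}_{i\in I_{2}},\ \cV_{2},\ \{\OO_{X}(E_{i})\}_{i\in I_{1}},\ \cV_{1}.
\]
We read this list backwards, and replace each $\OO_{X}(E_{i})$ by
\[
\cL_{i}=\OO_{X}(K_{X}+E_{i}).
\]
Serre duality and Lemma \ref{sections} give
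\begin{equation}\label{serre}
\Hom^{*}(\cV_{a},\cL_{i})=\begin{cases}k[-2]&i\in J_{a},\\0&i\notin J_{a}.\end{cases}
\end{equation}

\begin{proposition}\label{exceptional}
The collection
\[
(\cF_{1},\dots,\cF_{13})=(\cV_{1},\ \cL_{1},\cL_{2},\cL_{3},\ \cV_{2},\ \cL_{4},\cL_{5},\cL_{6},\cL_{7},\ \cV_{3},\ \cL_{8},\cL_{9},\cL_{10})
\]
is exceptional.
\end{proposition}
\begin{proof}
The $\cL_{i}$ are exceptional and mutually orthogonal, and so are the $\cV_{a}$ by Lemma \ref{orthogonal}. The bundle $\cV_{a}$ comes after $\cL_{i}$ exactly when $i\notin J_{a}$, and then $\Hom^{*}(\cV_{a},\cL_{i})=0$ by \eqref{serre}.

Now let $i\in J_{a}$. Tensoring \eqref{extension} with $\cL_{i}^{\vee}$ gives
\[
0\to\OO_{X}(-K_{X})\to\cL_{i}^{\vee}\otimes\cV_{a}\to\OO_{X}(R_{a,i})\to0.
\]
Neither line bundle has sections, by Condition \ref{cond}(1) and (4). The numerical hypothesis of Lemma \ref{acyclic} holds for $-K_{X}$, $R_{1,i}$, $R_{2,i}$ and $R_{3,i}$, where it reads
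\[
10=10,\qquad 15=6+9,\qquad 21=6+3\cdot3+6,\qquad 10=3+7.
\]
So both line bundles are acyclic, and $\Hom^{*}(\cL_{i},\cV_{a})=0$.
\end{proof}

\subsection{Projected skyscraper sheaves}

Let $\cA=\langle\cF_{1},\dots,\cF_{13}\rangle^{\perp}$, and let $\iota^{*}$ be the left adjoint of the inclusion $\iota\colon\cA\to\Db(X)$.

\begin{theorem}\label{existence}
Under Condition \ref{cond}, $\cA$ is a phantom, and $\iota^{*}\kappa(x)\neq0$ for every closed point $x\in X$.
\end{theorem}
\begin{proof}
The subcategory $\cA$ is admissible by Proposition \ref{exceptional}. Since
\[
\mathbf{Z}^{13}\cong K_{0}(X)\cong K_{0}(\cA)\oplus\mathbf{Z}^{13},
\]
we have $K_{0}(\cA)=0$.

Put $M_{13}=\kappa(x)$, and for $s=13,\dots,1$ define
\[
W_{s}=\Hom^{*}(\cF_{s},M_{s}),\qquad M_{s-1}=\Cone(W_{s}\otimes\cF_{s}\to M_{s}).
\]
Then $M_{0}=\iota^{*}\kappa(x)$. The object $M_{s}$ is an iterated extension of $\kappa(x)$ and the objects $W_{t}\otimes\cF_{t}[1]$ with $t>s$. So if $W_{s}^{n}\neq0$, then either $n=0$, or
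\begin{equation}\label{degrees}
n=u+w-1,\quad\text{where }\Hom^{u}(\cF_{s},\cF_{t})\neq0\text{ and }W_{t}^{w}\neq0\text{ for some }t>s.
\end{equation}
In \eqref{degrees} the bundles $\cF_{s}$ and $\cF_{t}$ have different ranks, because distinct members of the same rank are orthogonal.

We claim that $W_{s}$ lies in degrees $\geq0$ if $\cF_{s}$ has rank two, and in degrees $\geq-1$ if $\cF_{s}$ has rank one. We argue by descending induction on $s$. In the first case $u=2$ by \eqref{serre} and $w\geq-1$, so $n\geq0$. In the second case $u\geq0$ and $w\geq0$, so $n\geq-1$.

There is an exact triangle
\begin{equation}\label{triangle}
B\to\kappa(x)\to\iota^{*}\kappa(x)
\end{equation}
in which $B$ is an iterated extension of the objects $W_{t}\otimes\cF_{t}$. Each $\cF_{t}$ is locally free, so $\Hom^{*}(\kappa(x),\cF_{t})$ is concentrated in degree $2$. By the claim, $\Hom^{0}(\kappa(x),B)=0$. Thus $B\to\kappa(x)$ is not an isomorphism, and $\iota^{*}\kappa(x)\neq0$.
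\end{proof}

For points in general position, the objects $\iota^{*}\kappa(x)$ are simple, pairwise non-isomorphic, and have no negative self-Homs. Mattoo \cite{Mattoo} proved the corresponding statement for Krah's phantom.

\begin{proposition}
Suppose that $Z$ is in general position and lies on no cubic. Then for all closed points $x,y\in X$ and all $n\leq0$,
\[
\Hom^{n}(\iota^{*}\kappa(y),\iota^{*}\kappa(x))=\Hom^{n}(\kappa(y),\kappa(x)).
\]
\end{proposition}
\begin{proof}
Let $i\notin J_{a}$. By \eqref{extension} for the index $10$, the bundle $\cL_{i}^{\vee}\otimes\cV_{a}$ is an extension of the line bundles with classes
\[
-K_{X}+E_{10}-E_{i}\qquad\text{and}\qquad c_{a}-K_{X}-E_{10}-E_{i}.
\]
A section of the first would violate Definition \ref{gp}(3). A section of the second would violate Definition \ref{gp}(5) if $a=2$, and Definition \ref{gp}(3) if $a=3$. Hence $\Hom^{0}(\cL_{i},\cV_{a})=0$.

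It follows that $u\geq1$ in \eqref{degrees}, so every $W_{s}$ lies in degrees $\geq0$. Therefore $\Hom^{n}(\kappa(y),B)=0$ for $n\leq1$. The result follows from \eqref{triangle} and adjunction.
\end{proof}

\section{Surfaces with an Integral Anticanonical Curve}\label{section-cubic}

In this section $X$ is a complex rational surface and $j\colon C\to X$ is an integral curve in $|-K_{X}|$. It has arithmetic genus one and may be singular. We fix an admissible subcategory $\cA\subset\Db(X)$ with $K_{0}(\cA)=0$, and we will show that $\cA=0$. The idea of using the twist on $C$ defined by $\cA$ is due to Borisov and Kemboi \cite{BoK}.

\subsection{The twist}

For a perfect complex $G$ on $C$, take the exact triangle
\[
P_{G}\to j_{*}G\to Q_{G},\qquad P_{G}\in\cA,\quad Q_{G}\in\cA^{\perp}.
\]
Let $\epsilon\colon j^{*}P_{G}\to G$ be adjoint to the first map, and define a perfect complex $T_{G}$ on $C$ by the triangle
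\[
j^{*}P_{G}\xrightarrow{\ \epsilon\ }G\longrightarrow T_{G}\xrightarrow{\ \delta\ }j^{*}P_{G}[1].
\]
The next lemma is a case of Addington's result on restricting spherical functors \cite{Addington}. We give a direct proof, since $C$ may be singular.

\begin{lemma}\label{twist}
The graded vector spaces $\Hom^{*}_{C}(T_{G},T_{G})$ and $\Hom^{*}_{C}(G,G)$ are isomorphic.
\end{lemma}
\begin{proof}
We drop the subscript $G$. Since $\Hom_{X}^{*}(P,Q)=0$, the map
\begin{equation}\label{first-iso}
\Hom_{X}^{*}(P,P)\to\Hom_{C}^{*}(j^{*}P,G),\qquad f\mapsto\epsilon\circ j^{*}f,
\end{equation}
is an isomorphism.

The triangle $P\to j_{*}j^{*}P\to P\otimes\omega_{X}[1]$ gives a long exact sequence
\[
\dots\to\Hom_{X}^{n}(P,P)\xrightarrow{\ j^{*}\ }\Hom_{C}^{n}(j^{*}P,j^{*}P)\xrightarrow{\ \tau\ }\Hom_{X}^{n}(P,P\otimes\omega_{X}[1])\to\cdots.
\]
The second map of this triangle is the counit of Grothendieck duality, under the identification $j^{!}(P\otimes\omega_{X}[1])=j^{*}P$. Hence $g\mapsto\tau(g\circ\epsilon)$ is the composite
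\[
\Hom_{C}^{*}(G,j^{*}P)\cong\Hom_{X}^{*}(j_{*}G,P\otimes\omega_{X}[1])\to\Hom_{X}^{*}(P,P\otimes\omega_{X}[1]).
\]
This is an isomorphism, because $\Hom_{X}^{*}(Q,P\otimes\omega_{X})=0$ by Serre duality. So $j^{*}$ and $-\circ\epsilon$ are injective, and $\Hom_{C}^{*}(j^{*}P,j^{*}P)$ is the direct sum of their images. Applying $\Hom_{C}^{*}(-,j^{*}P)$ to the triangle defining $T$, we deduce that
\begin{equation}\label{second-iso}
\Hom_{X}^{n-1}(P,P)\to\Hom_{C}^{n}(T,j^{*}P),\qquad f\mapsto j^{*}f\circ\delta,
\end{equation}
is an isomorphism for all $n$. Now compare the long exact sequences
\begin{gather*}
\dots\to\Hom_{C}^{n}(T,j^{*}P)\xrightarrow{\epsilon\circ-}\Hom_{C}^{n}(T,G)\to\Hom_{C}^{n}(T,T)\to\cdots,\\
\dots\to\Hom_{C}^{n-1}(j^{*}P,G)\xrightarrow{-\circ\delta}\Hom_{C}^{n}(T,G)\to\Hom_{C}^{n}(G,G)\to\cdots.
\end{gather*}
Under \eqref{second-iso} and \eqref{first-iso}, both labelled maps become $f\mapsto\epsilon\circ j^{*}f\circ\delta$. So the third terms have the same dimension for every $n$.
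\end{proof}

We need the classification of spherical objects on $C$, due to Burban and Kreu\ss ler.

\begin{lemma}[{\cite[Proposition 4.13]{BuK}}]\label{spherical}
Let $T$ be a perfect complex on an integral complex projective curve of arithmetic genus one, with $\Hom^{*}(T,T)\cong\CC\oplus\CC[-1]$. Then $T$ is a shift of a simple vector bundle or of the skyscraper sheaf at a smooth point.
\end{lemma}

\begin{lemma}\label{dichotomy}
Let $G$ be a line bundle on $C$ or the skyscraper sheaf at a smooth point of $C$. Then either $P_{G}=0$, or $j^{*}P_{G}\cong G\oplus G[m]$ for some $m$.
\end{lemma}
\begin{proof}
We have $\Hom_{C}^{*}(G,G)\cong\CC\oplus\CC[-1]$. By Lemmas \ref{twist} and \ref{spherical}, $T_{G}\cong S[n]$, where $S$ is a vector bundle or the skyscraper sheaf at a smooth point. Since $[P_{G}]=0$ in $K_{0}(X)$, the complexes $T_{G}$ and $G$ have the same rank and determinant. Distinct smooth points of $C$ are not linearly equivalent, so in both cases $n$ is even and $S\cong G$.

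A map $G\to G[n]$ with $n$ even is zero or an isomorphism. If $G\to T_{G}$ is zero, then $j^{*}P_{G}\cong G\oplus G[n-1]$. Otherwise $j^{*}P_{G}=0$, and then $P_{G}=0$ by \eqref{first-iso}.
\end{proof}

\subsection{Supports}

\begin{theorem}\label{nonexistence}
A complex rational surface with an integral anticanonical curve admits no phantom.
\end{theorem}
\begin{proof}
The group $\Pic(X)$ is countable, and the $e$-torsion of $\Pic^{0}(C)$ is finite for each $e\geq1$. So we can choose a smooth point $x\in C$ such that no $\OO_{C}(ex)$ with $e\geq1$ is the restriction of a line bundle on $X$.

Suppose that $P_{\kappa(x)}\neq0$. By Lemma \ref{dichotomy}, its support meets $C$ exactly in $x$. By the choice of $x$, no curve on $X$ meets $C$ exactly in $x$. So $x$ is an isolated point of the support, and $P_{\kappa(x)}$ has a nonzero direct summand $M\in\cA$ supported at $x$. Let $N\in\cA^{\perp}$ be the projection of $\OO_{X}$. It has rank one, because $K_{0}(\cA)=0$, so its support is $X$. Then $M^{\vee}\otimes N$ is a nonzero complex supported at $x$, which contradicts $\Hom^{*}(M,N)=0$.

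Thus $\kappa(x)\in\cA^{\perp}$, which means that no object of $\cA$ has $x$ in its support. Lemma \ref{dichotomy} now forces $P_{G}=0$ for every line bundle $G$ on $C$. For any $M\in\cA$ we therefore have $\Hom_{C}^{*}(j^{*}M,G)=0$ for all line bundles $G$, and so $j^{*}M=0$.

Every $M\in\cA$ is thus supported away from $C$, so $M\otimes\omega_{X}\cong M$. By Serre duality, $\Hom^{*}(N,M)=0$ for all $N\in\cA^{\perp}$. Hence each line bundle on $X$ is the direct sum of an object of $\cA$ and an object of $\cA^{\perp}$. The first summand has proper support, so it is zero. All line bundles then lie in $\cA^{\perp}$, and $\cA=0$.
\end{proof}

\section{Which Rational Surfaces Have a Phantom}\label{section-criterion}

\subsection{Points in general position}

\begin{theorem}\label{criterion}
Let $X$ be the blowup of $\PP^{2}$ in a finite set $Z$ in general position. If $Z$ lies on no cubic, then $X$ admits a phantom. If $k=\CC$, the converse holds.
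\end{theorem}
\begin{proof}
Suppose that $Z$ lies on no cubic. Then evaluations at the points of $Z$ span the dual of the ten-dimensional space of cubic forms, so some ten points of $Z$ lie on no cubic. Their blowup has a phantom by Remark \ref{gp-implies} and Theorem \ref{existence}. Hence so does $X$.

Suppose that $k=\CC$ and $Z$ lies on a cubic. If $Z$ has at most eight points, then $X$ is del Pezzo and has a smooth irreducible anticanonical curve. Otherwise the cubic is integral, since the union of a line and a conic contains at most $2+5$ points of $Z$. It is smooth at the points of $Z$ by Definition \ref{gp}(3), so its strict transform is anticanonical. In both cases Theorem \ref{nonexistence} applies.
\end{proof}

\subsection{Unnodal surfaces and Coble surfaces}

The following argument is classical; compare \cite{CD}.

\begin{lemma}\label{cremona}
Suppose that, in every presentation of $X$ as a blowup of $\PP^{2}$ in distinct points, no three of the points are collinear. Then in every such presentation the points are in general position.
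\end{lemma}
\begin{proof}
By Section \ref{quadratic}, we may apply a quadratic transformation centered at any three points to any such presentation, and we obtain another one. Write $(d;m_{1},m_{2},\dots)$ for the class $dH-\sum m_{i}E_{i}$ up to the order of the points, with exponents for repetitions. Quadratic transformations centered at points of multiplicities $(2,2,2)$, $(3,1,1)$, $(2,1,1)$ and $(1,1,1)$ in turn give
\[
(5;3,2^{3},1^{6})\mapsto(4;3,1^{9})\mapsto(3;2,1^{7})\mapsto(2;1^{6})\mapsto(1;1^{3}).
\]
So if any of these five classes is effective, some presentation has three collinear points.
\end{proof}

\begin{theorem}\label{unnodal}
Let $X$ be an unnodal rational surface. If $H^{0}(X,\OO_{X}(-K_{X}))=0$, then $X$ admits a phantom. If $k=\CC$, the converse holds.
\end{theorem}
\begin{proof}
The surface $\PP^{1}\times\PP^{1}$ has a smooth irreducible anticanonical curve, so it is covered by Theorem \ref{nonexistence}. Any other unnodal rational surface has a birational morphism to $\PP^{2}$, since it has none to $\mathbf{F}_{n}$ with $n\geq2$. An infinitely near point, or a line through three of the points blown up, would give a smooth rational curve of self-intersection at most $-2$. By Lemma \ref{cremona}, $X$ is the blowup of a set $Z$ in general position. Sections of $\OO_{X}(-K_{X})$ are cubic forms vanishing on $Z$, so Theorem \ref{criterion} gives the result.
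\end{proof}

Now let $X$ be a \emph{Coble surface}, by which we mean the blowup of the nodes of an irreducible plane sextic with ten nodes. The strict transform $\Gamma$ of the sextic lies in $|-2K_{X}|$ and has $\Gamma^{2}=-4$. A general complex Coble surface has no $(-2)$-curve \cite[Section 3]{CD}.

\begin{theorem}\label{coble}
A Coble surface with no $(-2)$-curve admits a phantom.
\end{theorem}
\begin{proof}
A smooth rational curve $R\neq\Gamma$ has $-2K_{X}.R=\Gamma.R\geq0$, so $R^{2}\geq-2$ by adjunction, and hence $R^{2}\geq-1$. In every blowdown to $\PP^{2}$ the image of $\Gamma$ has degree six, so it is never a line. By Lemma \ref{cremona}, the ten nodes are in general position. A cubic through them would meet the sextic with multiplicity at least $20>18$, which is impossible. So Theorem \ref{criterion} applies.
\end{proof}

\begin{remark}
For the collections of \cite{Krah} and \cite{MXY2} to be exceptional, $|-2K_{X}+E_{10}|$ must be empty. On a Coble surface this system contains $\Gamma+E_{10}$, for every choice of blowdown.
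\end{remark}

\subsection{Points in special position}

Condition \ref{cond} is weaker than general position, as the following example shows.

\begin{proposition}\label{conic}
Let $p_{1},p_{2},p_{3}$ be general points of $\PP^{2}$, and let $p_{4},\dots,p_{10}$ be general points of a smooth conic $\Gamma$. Then Condition \ref{cond} holds, so the blowup admits a phantom.
\end{proposition}
\begin{proof}
Each requirement is open on an irreducible parameter space, so we check them one at a time. Any five general points lie on a smooth conic. Hence a requirement involving at most five of the points on $\Gamma$ holds by Lemma \ref{nonempty}. This covers (2), (3) and the systems $|R_{3,i}|$.

A cubic through all ten points would contain $\Gamma$, leaving a line through $p_{1},p_{2},p_{3}$. For $i\geq4$, a member of $|R_{1,i}|$ would contain $\Gamma$ by B\'ezout's theorem, leaving a conic through $p_{1},p_{2},p_{3}$ that is singular at $p_{i}$. Neither exists.

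For $i\leq3$, the quartic forms that are triple at $p_{i}$ form a space of dimension $9$, and no nonzero one vanishes on $\Gamma$. Seven general points of $\Gamma$ and two general points of $\PP^{2}$ then impose independent conditions, so $|R_{1,i}|$ is empty.

Finally let $i\geq4$, and take $p_{1},p_{2},p_{3}$ to be the coordinate points. The quintic forms that are double at these points form a space of dimension $12$. It contains $xyz$ times every quadratic form, so a triple point at $p_{i}$ imposes six independent conditions. No nonzero member of the remaining six-dimensional space vanishes on $\Gamma$. Indeed, the residual cubic would be singular at the coordinate points, hence equal to $xyz$, and it would have to pass through $p_{i}$. So six further general points of $\Gamma$ impose independent conditions, and $|R_{2,i}|$ is empty.
\end{proof}

\begin{remark}
The surfaces in Proposition \ref{conic} are the blowups of $\mathbf{F}_{3}$ in nine general points, with the conic as negative section. In \cite{HLSZ}, the existence part of \cite[Conjecture 4.11]{Looming} for $n\geq3$ is reduced to this case. That case is settled there over $\CC$ by computing forty determinants of size up to $1890$.
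\end{remark}

Our construction does not apply to every surface without an anticanonical divisor. For instance, if $Z$ consists of the ten intersection points of five general lines, then $Z$ lies on no cubic but the systems $|R_{1,i}|$ are nonempty. To see this, take the three lines that miss $p_{i}$. Their three intersection points are the only points of $Z$ off the two lines through $p_{i}$, and the quartic needed in $|R_{1,i}|$ exists exactly when the bundle $\cL_{i}^{\vee}\otimes\cV_{1}$ has a section. Such a section is supplied by \eqref{extension}: if $p_{l}$ is one of those three points, the triangle of lines missing $p_{l}$ is a member of $|-K_{X}+E_{l}-E_{i}|$ precisely when it contains $Z\setminus\{p_{l}\}$ and is singular at $p_{i}$, and both conditions hold. The argument of Section \ref{section-cubic} also has limits, since it needs an integral curve. We are left with the following.

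\begin{question}\label{question}
Does an arbitrary complex rational surface admit a phantom if and only if it has no anticanonical divisor?
\end{question}

\end{document}
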